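# Beating factor 2 for minimum-cost strongly connected spanning subgraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $(2-\varepsilon)$-approximation for the minimum-cost strongly connected spanning subgraph problem with arbitrary nonnegative arc costs, where $\varepsilon>0$ is an absolute constant. This improves the factor 2 of Frederickson and JáJá (1981). The guarantee holds against the cut LP, whose integrality gap is therefore bounded away from 2.

## 1. Introduction

Given a strongly connected digraph $(V,E)$ with rational costs $c\ge0$, we seek a cheapest strongly connected spanning subgraph. The cut relaxation is
$$\mathrm{LP}=\min\Big\{c(x):\ x\ge 0,\ \sum_{e\text{ enters }X}x_e\ge1\ \text{ for all }\emptyset\ne X\subsetneq V\Big\}.$$

**Previous results.** Frederickson and JáJá [7] obtained factor 2 by taking the union of a cheapest in-arborescence and a cheapest out-arborescence. Laekhanukit, Oveis Gharan and Singh [14] showed that the integrality gap is at least $3/2$. Hershkowitz, Kehne and Ravi [11] round LP solutions whose nonzero entries are at least $f$ within a factor $2-f$.

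For unit costs, Khuller, Raghavachari and Young [13] obtained about $1.64$. Vetta [17] and Berman, DasGupta and Karpinski [3] gave $3/2$. In November 2026, Hajiaghayi and Yun [10] went below $3/2$, and recorded that 2 remains the best factor known for general costs. Neuwohner, Silina and Zlatin [16] note that nothing better than 2 is known even for strongly connecting an oriented tree with unit-cost links.

**Theorem.** *There are an absolute constant $\varepsilon>0$ and a deterministic polynomial-time algorithm that finds a strongly connected spanning subgraph of cost at most $(2-\varepsilon)\,\mathrm{LP}$.*

The proof gives a very small $\varepsilon$, which we do not compute.

**Corollary.** *Weighted strong connectivity augmentation has a $(2-\varepsilon)$-approximation. So does the minimum-cost equivalent digraph problem, with or without required arcs.*

Indeed, give existing or required arcs cost zero. For equivalent digraphs, apply the theorem in each strong component and add a cheapest arc for each covering pair of the condensation [15].

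**Method.** The starting point is the idea of Berman, DasGupta and Karpinski [3]. They match entering requirements of the arborescence LP with leaving requirements, so that a matched arc serves one of each. Their requirements are attached to single vertices, and their costs are uniform. We instead match whole chains of cuts from the two laminar arborescence duals. We finish as their maximization algorithm does: make one arborescence free and optimize the other. We use none of their theorems; [10] reports a gap in one case of their analysis.

The difficulty is that using one matched arc can change which arcs are usable at arbitrarily many lower levels of a laminar family. Section 4 bounds the total effect of such changes. Sections 5 and 6 show that there is always enough to share.

## 2. Tools

Parallel arcs are allowed. An arborescence is spanning, and is directed away from its root unless called an in-arborescence.

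**Fact A** (Edmonds [5]). If $u\ge0$ gives total value at least 1 to the arcs entering each nonempty set avoiding $r$, then $u$ dominates a convex combination of arborescences rooted at $r$. Cheapest arborescences can be found in polynomial time. Hence [9], over their convex hull and its faces, we can solve LPs, find relative interior points, and compute convex decompositions in polynomial time.

**Fact B** (maximum entropy; see [18], and [2] for its use in rounding). Let $u$ be in the relative interior of the convex hull of a family $\mathcal F$ of arc sets. There are weights $\lambda_e>0$ such that the distribution on $\mathcal F$ proportional to $\prod_{e\in T}\lambda_e$ has marginals $u$.

**Fact C** (Aldous–Broder [1, 4]; for general chains see [6]). Every strongly connected digraph with positive arc weights carries an irreducible Markov walk along its arcs with the following property. From any start, the first-entrance arcs form an arborescence rooted at the start, with probability proportional to the product of its weights. The walk is the time reversal of the chain that moves backward along an entering arc chosen in proportion to its weight.

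**Fact D** (Georgiadis–Tarjan [8]). Suppose every vertex is reachable from $s$. There are two linear orders, both starting with $s$, such that:

- in each order, every other vertex has an entering arc from an earlier vertex;
- if $u$ is reachable from $s$ avoiding $v$, then $u$ precedes $v$ in at least one order.

To derive this, take a *low-high* preorder of the dominator tree, which exists by [8]. In it, each $v\ne s$ has either an arc from its parent, or arcs from both an earlier vertex and a later non-descendant. The second order is the preorder with all lists of children reversed.

The next lemma is a weak form of a theorem of Jiang, Munagala and Wang [12].

**Lemma 1.** *For every $\eta>0$ there is $k_0$ with the following property. For any random linear order of a finite set, there is a fixed subset $W$ of size at most $k_0$ such that each element outside $W$ precedes all of $W$ with probability at most $\eta$.*

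*Proof.* Take an integer $j\ge4/\eta$. A random element strictly precedes $j$ independent copies of itself with probability at most $1/(j+1)$. By the minimax theorem, there is a random nonempty set $W'$ of size at most $j$, independent of the order, such that each fixed element strictly precedes all of $W'$ with probability at most $\eta/4$.

For each order, let $\theta$ be the first element such that $W'$ has a member at or before $\theta$ with probability at least $1/2$. Each fixed element strictly precedes $\theta$ with probability at most $\eta/2$. The union of $\lceil\log_2(2/\eta)\rceil$ independent copies of $W'$ has no member at or before $\theta$ with probability at most $\eta/2$. Let $W$ be an outcome of this union that satisfies the same bound. ∎

**Lemma 2.** *Let $T_0,\dots,T_t,T$ be independent, identically distributed arborescences rooted at $w$, and let $U=T_0\cup\dots\cup T_t$. As functions of these trees, one can declare some vertices exceptional and define sets $A_v\subseteq T$ for $v\ne w$ such that:*

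1. *each $v$ is exceptional with probability at most $1/(t+1)$;*
2. *$U\cup A_v$ contains a path that avoids $v$ and runs from $w$ to the $T$-parent of $v$;*
3. *the sets $A_v$ of non-exceptional vertices are pairwise disjoint.*

*Proof.* Ancestors refer to $T_0$. Let $\mathrm{rank}(v,T')$ be the largest $j$ such that $T_0\cup T'$ has a path from $w$ to $v$ avoiding the $j$ nearest proper ancestors of $v$. Call $v$ exceptional if $\mathrm{rank}(v,T)>\mathrm{rank}(v,T_i)$ for $i=1,\dots,t$. Symmetry gives part 1.

Let $P_v$ be a path in $(T_0\cup T)-v$ from $w$ to the $T$-parent of $v$, with the fewest arcs outside $T_0$. Let $X_v$ be the set of vertices of $U-v$ that are unreachable from $w$. They are proper descendants of $v$. Let $A_v$ consist of the arcs of $P_v\setminus T_0$ with head in $X_v$. For part 2, go in $U-v$ to the last vertex of $P_v$ outside $X_v$, and then follow $P_v$.

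For part 3, suppose that $f\in A_v\cap A_{v'}$ has head $b$. Both $v$ and $v'$ are ancestors of $b$; say $v$ is above $v'$. Let $Z$ be the vertex set of the $T_0$-path from $v$ to the parent of $v'$.

The part of $P_v$ before $b$ avoids $Z$, since otherwise we could follow $T_0$ from $Z$ to $b$ and save $f$. The part of $P_{v'}$ from $b$ onward avoids $Z$, since otherwise we could follow $T_0$ from $w$ to $Z$ and save $f$. Joining these parts and appending the $T$-arc into $v'$ shows that $\mathrm{rank}(v',T)\ge|Z|$.

If $\mathrm{rank}(v',T_i)\ge|Z|$ for some $i$, then $v'$, and hence $b$, is reachable in $U-v$. This contradicts $b\in X_v$. So $v'$ is exceptional. ∎

## 3. The algorithm

Fix a root $r$ and an optimal LP solution $x$. If $c(x)=0$, return the zero-cost arcs. Otherwise scale so that $c(x)=1$. The algorithm has one parameter, a small constant $\tau\in(0,1/2)$, which is chosen last.

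If a cheapest out- or in-arborescence rooted at $r$ costs less than $1-\tau^2$, return the union of the two. By Fact A it costs at most $2-\tau^2$. Assume from now on that both cost at least $1-\tau^2$.

Superscript $+$ refers to out-arborescences. Reversing all arcs gives the corresponding definitions and statements for in-arborescences, marked $-$.

### 3.1 Perturbing the costs

Over the convex hull of out-arborescences, minimize
$$F(u)=(1-\tau)c(u)+\tau\sum_e c_e\max(u_e-x_e,0)=1-\tau+\max_{(1-\tau)c\le c'\le c}c'(u-x).$$
LP duality gives a minimizer $u$ and a cost vector $c^+$, with $(1-\tau)c\le c^+\le c$, such that $u$ also minimizes $c^+$.

Fact A gives $F(u)\le1-\tau$. Therefore $1-\tau^2\le c(u)\le1$ and $\sum_e c_e\max(u_e-x_e,0)\le\tau$. It follows that $\sum_e c_e|u_e-x_e|\le2\tau+\tau^2$.

Let $\mathcal F^+$ be the family of $c^+$-cheapest out-arborescences, and let $Y^+\le1$ be their $c^+$-cost. Mix $u$ with a relative interior point of $\mathrm{conv}\,\mathcal F^+$, giving the latter weight $\tau/6$. The result $x^+$ is a relative interior point with $\sum_e c_e|x^+_e-x_e|\le3\tau$. Thus
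$$\sum_e c_e|x_e^+-x_e^-|\le6\tau. \tag{1}$$

### 3.2 The laminar families

Run Edmonds' contraction procedure for $c^+$ without a root. Start with the singletons and $y=0$. Call an arc $e$ *tight* if $c_e^+=\sum_{S:\,e\text{ enters }S}y_S$. While there are several maximal sets, raise the weight of each until it has a tight entering arc, and then merge the maximal sets on a cycle of tight arcs into a new set.

Keep $V$, the singletons, and the sets of positive weight. These are the *$+$ nodes*. They form a tree under inclusion, and each is strongly connected by tight arcs.

The *level graph* of a non-leaf node $S$ has the children of $S$ as vertices and the tight arcs between different children as arcs. It is strongly connected.

Consider the following top-down construction. Each node $S$ receives an *entry arc* $e_S$. The node $V$ receives a dummy arc with head $r$. We give it $x^+$-value 1 and regard it as entering all nodes containing $r$. At $S$, choose an arborescence of the level graph, rooted at the child containing the head of $e_S$. This choice *offers* $e_S$ to that child, and offers every other child its arborescence arc.

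If every child takes its offer, the non-dummy entry arcs form an arborescence. It uses only tight arcs, enters each node avoiding $r$ once, and enters no node containing $r$. Every arborescence with these properties arises in this way. They are exactly the arborescences attaining the lower bound $\sum_{S\not\ni r}y_S$, so they constitute $\mathcal F^+$. In each of them, the head of $e_S$ reaches all of $S$ within $S$.

Keep the level graphs fixed, and now reset $y_S=0$ for nodes containing $r$. Then $\sum_Sy_S=Y^+$. Put $d(S)=\sum_{e\text{ enters }S}|x_e^+-x_e^-|$. For a $-$ node $R$, define $d(R)$ using leaving arcs. By (1),
$$\sum_Sy_Sd(S)\le6\tau,\qquad \sum_Ry_Rd(R)\le6\tau. \tag{2}$$

### 3.3 Long paths and triples

The *height* of a node is the largest weight of a descending path starting there. Each non-leaf node designates a child of maximum height as its *tall child*. The links to tall children partition the nodes into *long paths*, each ending at a leaf. Write $|J|$ for the weight of a path $J$ of nodes.

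Identify a long path $\Pi$ with the interval $(0,|\Pi|]$. From the bottom up, each node $S$ occupies a subinterval of length $y_S$. A *point* $p$ has a coordinate $z_p$ and a node $S_p$. On the $-$ side we write $\Delta$, $q$, $z_q$ and $R_q$. The points of each side have total measure at most 1.

Let $\bar x=\min(x^+,x^-)$. A *triple* $(e,p,q)$ consists of an arc $e$ with $\bar x_e>0$ and points $p,q$ such that $e$ enters $S_p$ and leaves $R_q$. Give triples the measure $(\bar x_e/c_e)\,dp\,dq$, called *mass*.

Integrating out either point leaves a density between $(1-\tau)\bar x_e$ and $\bar x_e$. In particular, the marginal densities of $p$ and $q$ are at most 1. The total mass is at least $(1-\tau)^2c(\bar x)\ge1-8\tau$.

For a path $J$ of $+$ nodes and an arc set $T$, define
$$G(J,T)=\max_{u\text{ reaches }v\text{ in }T}\ \sum_{S\in J:\ u\notin S,\ v\in S}y_S .$$
For $-$ nodes, sum instead over the nodes that contain $u$ but not $v$.

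Let $S(e)$ be the largest $+$ node that $e$ enters. Let $g(e,\Delta)$ be the weight of the nodes $R\in\Delta$ that contain the tail of $e$ and satisfy $S(e)\not\subseteq R$. Then
$$e\in T\in\mathcal F^+\quad\Longrightarrow\quad G(\Delta,T)\ge g(e,\Delta). \tag{3}$$

### 3.4 Matching and completion

Form a bipartite multigraph on the $+$ long paths and the $-$ long paths. It has an edge $(e,\Pi,\Delta)$ whenever the triples with arc $e$, $p\in\Pi$ and $q\in\Delta$ have positive mass. The value of this edge is that mass divided by $\max(|\Pi|,|\Delta|)$. These values form a fractional matching.

1. Write the fractional matching as a convex combination $\sum_i\pi_iM_i$ of matchings.
2. Find points $u^i\in\mathrm{conv}\,\mathcal F^+$, subject to $\sum_i\pi_iu^i\le2x^+$, that maximize
$$\sum_i\pi_i\sum_{(e,\Pi,\Delta)\in M_i}g(e,\Delta)\,u^i_e. \tag{4}$$
3. Decompose $x^+$ and all the $u^i$ into members of $\mathcal F^+$. Call these arborescences *listed*.
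4. For each listed $T$, make its arcs free and add a cheapest in-arborescence.
5. Repeat with the two sides exchanged, and return the cheapest subgraph found.

By Fact A and the integrality of the bipartite matching polytope, this takes deterministic polynomial time. All randomness below belongs to the analysis.

## 4. Steering a random arborescence

This section is stated for the $+$ side. It holds for the $-$ side by reversal.

### 4.1 Sources

Apply Fact B to $x^+$ and $\mathcal F^+$. For a node $C$ and $v\in C$, let $Z_C(v)>0$ be the total $\lambda$-weight of the top-down constructions inside $C$ that start at $v$. Given $e_S$, the level arborescence at $S$ has product weights: an arc $e$ into $v\in C$ has weight $\lambda_eZ_C(v)$. Given their entry arcs, the children are independent.

By Fact C, we can generate each level arborescence by a walk started at the child containing the head of $e_S$. Call this the *natural process*. It satisfies $\Pr(e_S=e)=x_e^+$ for every arc $e$ entering $S$.

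A *source* is a pair $\sigma=(C,w)$ of distinct siblings, called its *node* and its *pivot*. It is *active* if the walk at their parent visits $w$ before $C$. Let $\alpha_\sigma$ be the probability of this event.

Given that $\sigma$ is active, the strong Markov property shows that $e_C$ is distributed as the first-entrance arc of a walk from $w$. This distribution does not depend on the higher levels or on the walk before $w$. Let $P_\sigma$ be the resulting law of the process inside $C$, and write $P_\sigma^Y(e)=P_\sigma(e_Y=e)$ for nodes $Y\subseteq C$.

We also allow a *trivial source* with node $V$. It is always active, and its law is the natural one.

A *move* $m$ consists of a source $\sigma_m$ and a descending path $I_m$ that starts at the node of $\sigma_m$. A family of moves is *$k$-sparse* if:

- each node lies in at most $k$ of the paths;
- at most $k$ pivots are used at each level;
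- every source has $\alpha_\sigma\ge1/k$.

The link to a tall child $C$ is *$\eta$-flexible* if some source with node $C$ has $\alpha_\sigma\ge1-\eta$. An *$\eta$-partition* is obtained by cutting the long paths at any set of $\eta$-flexible links, possibly empty. Its parts are *segments*. We ignore segments of weight zero.

**Lemma 3.** *For every $\eta\in(0,1/2)$ there is $k$ with the following property. In each segment $J$ of an $\eta$-partition one can choose a lower part, its* band*, which may be empty. Each nonempty band receives at most $k$ moves, whose paths contain the band and end at the bottom of $J$. Moreover:*

1. *the total weight outside bands is at most $2\eta$;*
2. *for each nonempty band, one of its sources is active with probability at least $1-2\eta$;*
3. *the moves split into at most $k$ families, each $k$-sparse.*

*Proof.* A segment that starts below a cut link is its own band and uses the source of that link. These moves form one family.

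Now let $J$ be the top segment of a long path $\Pi$. Let $A$ be the node at coordinate $(1-\eta)|\Pi|$. If $A\notin J$, the band is empty. Otherwise the band starts at $A$, and we call $A$ a *reference*. This loses weight at most $\eta|\Pi|$. Any reference strictly inside $A$ belongs to a long path of weight less than $(1-\eta)|\Pi|$.

Take $k_0$ from Lemma 1, and take $L$ with $(1-\eta)^{L-1}\le\eta/k_0$. Classify references by $\lfloor\log_{1/(1-\eta)}|\Pi|\rfloor$ modulo $L$. Within a class, a reference strictly inside $A$ has path weight at most $\eta|\Pi|/k_0$.

For each class, process the nodes bottom-up. Each node passes at most $k_0$ pairwise disjoint *pending* references to its parent. At a node $B$, collect those of its children and do the following.

- If there are more than $k_0$, order them randomly using the natural process: compare two by which branch the walk at their lowest common ancestor visits first. Apply Lemma 1 and keep only $W$ pending. Each other reference $A$ receives one source for each $A'\in W$, namely the pair of children of their lowest common ancestor containing $A$ and $A'$. One of these sources is active with probability at least $1-\eta$.
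- Next, if $B$ is itself a reference of this class, empty the bands of the references still pending, and make $B$ the only pending reference. This loses at most $\eta$ times the weight of $B$'s long path.

References pending at the end receive the trivial source. Finally, delete sources with $\alpha_\sigma<\eta/k_0$. Parts 1 and 2 follow.

A move through a node $X$ belongs either to the band containing $X$ or to a reference pending after $X$ is processed. So each class has at most $k_0+k_0^2$ such moves. Each pivot used at $X$ contains one of the at most $k_0$ references pending after the first step at $X$. This proves part 3 for large enough $k$. ∎

Let $S$ be a band node and let $u\ge0$ be a vector on arcs. An arc $e$ entering $S$ is *$u$-typical* for a move $m$ of that band if $u_e\le2kP^S_{\sigma_m}(e)$. Then
$$\sum_{e\text{ typical for no move}}u_e\ \le\ 4\eta+2\sum_{e\text{ enters }S}|u_e-x_e^+|. \tag{5}$$
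Indeed, each arc on the left satisfies $u_e/2\le u_e-\sum_mP^S_{\sigma_m}(e)$. By part 2, the positive parts of $x_e^+-\sum_mP^S_{\sigma_m}(e)$ sum to at most $2\eta$.

### 4.2 The total influence of sources

Fix a node $X$ and an arc $f$ entering it. For a node $Y\supseteq X$, let $K_Y(e)$ be the probability that $e_X=f$ when the natural process is started from $e_Y=e$. For a source $\sigma$ whose node contains $Y$, put
$$\mathrm{dev}_{\sigma,Y}(e)=|K_Y(e)-P^X_\sigma(f)|.$$
The *span* of $(\sigma,Y)$ is the path from the node of $\sigma$ to $Y$, including both ends. The next lemma uses Doeblin's coupling of two independent copies.

**Lemma 4.** *Consider a list of such pairs, all with $\alpha_\sigma\ge\kappa$, in which each node lies in at most $n$ spans. Then*
$$\sum_{(\sigma,Y)}\sum_eP^Y_\sigma(e)\,\mathrm{dev}_{\sigma,Y}(e)\le 2n^2\kappa^{-2}x_f^+ .$$

*Proof.* Split the list into at most $n$ sublists, each using at most one source per node. Fix a sublist and consider only its sources. Run two independent natural processes. Let $N_Y$ be the event that no source with node strictly below $Y$ is active in both.

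Start the copies at $Y$ from arcs $e$ and $e'$. After the first source that is active in both, they have the same conditional law. Hence
$$|K_Y(e)-K_Y(e')|\le\Pr(N_Y,\text{ copy 1 has }e_X=f)+\Pr(N_Y,\text{ copy 2 has }e_X=f).$$

Now start both copies at $V$. Given that $\sigma$ is active in both, their arcs at $Y$ are independent with law $P^Y_\sigma$. Therefore
$$\alpha_\sigma^2\sum_eP^Y_\sigma(e)\,\mathrm{dev}_{\sigma,Y}(e)\le2\Pr(\sigma\text{ active in both},\ N_Y,\ \text{copy 1 has }e_X=f).$$
On this event, the lowest node with a source active in both copies lies in the span of $(\sigma,Y)$. So at most $n$ of these events occur together, and the right sides sum to at most $2nx_f^+$. Sum over the sublists. ∎

### 4.3 Executing plans

A *plan* for a move $m$ specifies an entry arc for each node of $I_m$. For each non-leaf node of $I_m$, it also specifies a level arborescence rooted at the child containing the head of that arc. Children outside $I_m$ take their offers. A node of $I_m$ other than the first may receive an arc different from its offer. We call this a *substitution*.

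Let a random object $\omega$ specify, for each move, either a plan or no plan. Call $\omega$ *$D$-bounded* if, for every move $m$, every arc $e$, and every $Y$ that is a node of $I_m$ or a child of one,
$$\Pr(m\text{ has a plan giving }e\text{ to }Y)\le D\,P^Y_{\sigma_m}(e).$$
Plans for different moves may be arbitrarily correlated.

**Lemma 5.** *For all $k,D\ge1$ and $\zeta>0$ there is $\gamma>0$ with the following property. Given a $k$-sparse family of moves and a $D$-bounded $\omega$, one can generate, jointly with $\omega$, a top-down construction and a set of* executed *moves with disjoint paths such that:*

1. *the plans of executed moves are followed, and every node takes its offer except at their substitutions;*
2. *$\Pr(e_X=f)\le2x_f^+$ for all $X$ and $f$;*
3. *for each move $m$ and each function $\phi(\omega)\in[0,1]$ that vanishes when $m$ has no plan,*
$$\mathbb E\big[\phi\cdot\mathbf 1(m\text{ is executed})\big]\ge\gamma\,(\mathbb E\phi-\zeta).$$

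*Proof.* Choose $t$ with $D/(t+1)\le\zeta/2$. A small $\delta>0$ will be chosen at the end.

**Coins.** All of the following choices are independent of one another and of $\omega$. Mark each move with probability $\delta$. Select each level with probability $\delta$, and let it choose one of its pivots, if any, uniformly.

A move is *armed* if it is marked and its first node lies on no other marked path. Armed moves have disjoint paths. A level is *open* if it is selected, has a pivot, and its node lies on no marked path.

**Construction.** An armed move with the trivial source is executed if it has a plan. Levels on executed paths follow their plans. Every other level that is not open runs naturally.

At an open level with chosen pivot $w$, run the natural walk until it first visits $w$. Let $P$ be the set of children visited so far. They receive their natural offers.

Let $\nu$ be the law of the first-entrance arborescence from $w$. Independently of $P$, form a *pool* of arcs:

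- Put in independent samples $T_0,\dots,T_t$ from $\nu$.
- For each move with pivot $w$ that has a plan, let $v$ be its first node and $e$ the planned entry arc of $v$. Sample $T$ from $\nu$ conditioned to contain $e$. Add $e$ to the pool. If $v$ is not exceptional in the sense of Lemma 2, also add $A_v$.

For each move, the law of its tree $T$ is at most $D\nu$ and is independent of $T_0,\dots,T_t$. Each child is the first node of at most $k$ moves. So part 3 of Lemma 2 gives
$$\Pr(e\in\text{pool})\le D'\,\nu(e\in T),\qquad D'=t+1+2kD. \tag{6}$$

Call a child $u\ne w$ *good* if $\alpha_{(u,w)}\ge1/(2k)$. Take $T_0$ together with all pool arcs into good children, and contract $P$ to a root. Choose one of the two orders of Fact D uniformly.

Consider a child outside $P$. If it starts an armed move with pivot $w$ whose planned entry arc is forward in this order, choose that arc and execute the move. Otherwise choose any forward entering arc. These choices complete a level arborescence, so part 1 holds. A child outside $P$ that is not good receives its $T_0$-arc, as it would naturally.

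**Marginals.** Fix $X$ and $f$. We claim that, for a constant $C_0$ depending only on $k$ and $D'$,
$$\mathbb E\,\big|\Pr(e_X=f\mid\omega,\text{coins})-x_f^+\big|\le C_0\delta\,x_f^+. \tag{7}$$

Condition on $\omega$ and the coins, and follow the nodes from $V$ down to $X$. For a move $m$ starting on this route, let $Y_m$ be the first node of the route below $I_m$, or $X$ if $X\in I_m$.

The transitions along the route are natural except in disjoint *blocks*. A block starts at an open level, with pivot $w$, whose next node $C$ is good. It ends at $Y_m$ if there is an armed move $m$ with source $\sigma=(C,w)$, and at $C$ otherwise. An armed move with the trivial source also gives a block, from $V$ to $Y_m$.

Replace the blocks by natural transitions one at a time, from the bottom up. Consider the replacement of one block; everything below it is already natural. The event $C\in P$, and the transitions on this event, are unchanged. Given $C\notin P$, the natural probability of $e_X=f$ is $P^X_\sigma(f)$. The modified process instead either continues naturally from a pool arc at $C$, or follows the plan to $Y_m$. So the replacement changes the probability of $e_X=f$ by at most
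$$\sum_{e\text{ into }C}\Pr(e\in\text{pool}\mid\omega)\,\mathrm{dev}_{\sigma,C}(e)\ +\ \mathrm{dev}_{\sigma,Y_m}(\text{planned arc at }Y_m).$$
The second term is omitted if there is no armed move with a plan. For the trivial source, only the second term occurs.

Each possible term occurs with probability at most $\delta$, independently of $\omega$. Take expectations using (6) and $D$-boundedness. Each node lies in at most $3k$ spans of the pairs $(\sigma,C)$ and $(\sigma_m,Y_m)$. Lemma 4, with $n=3k$ and $\kappa=1/(2k)$, now gives (7). Part 2 follows when $C_0\delta\le1$.

**Execution.** A move with the trivial source is armed with probability at least $\delta(1-k\delta)$, independently of $\omega$. This gives part 3 for such moves.

Let $m$ have source $(v,w)$ at the level of $S$. Condition on $m$ being marked, this level being selected, and $w$ being chosen. This event has probability at least $\delta^2/k$ and is independent of $(\omega,e_S)$. Except with probability $2k\delta$, no other marked path contains $S$ or $v$. In that case the level is open and $m$ is armed.

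By (7), at an additive error of at most $C_0\delta$, we may treat $e_S$ as naturally distributed and independent of $\omega$. Then $P$ is naturally distributed and independent of $\omega$ and the pool.

The probability that $m$ has a plan and $v$ is exceptional is at most $D/(t+1)\le\zeta/2$. If $m$ has a plan and $v$ is not exceptional, the pool contains a path avoiding $v$ from $w$ to the child containing the tail of the planned arc. Fix such a path, and let $u$ be its last vertex that is not good; $w$ is one such vertex. Then
$$\Pr(u\in P,\ v\notin P)\ge\frac1k-\frac1{2k}=\frac1{2k}.$$
On this event the tail is reachable, avoiding $v$, in the contracted graph. By Fact D, the planned arc is forward with probability at least $1/2$. Consequently
$$\mathbb E\big[\phi\cdot\mathbf 1(m\text{ is executed})\big]\ge\frac{\delta^2}{k}\left(\frac{\mathbb E\phi-\zeta/2}{4k}-(2k+C_0)\delta\right).$$
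Part 3 follows once $(2k+C_0)\delta\le\zeta/(8k)$. ∎

### 4.4 Turning free paths into savings

Say that the algorithm *wins* if, for all sufficiently small $\tau$, its output costs at most $2-\gamma$ for some $\gamma>0$. Both $\gamma$ and the bound on $\tau$ may depend on the constants in the statement, but not on the instance. Also, $\gamma$ does not depend on $\tau$.

**Proposition 6.** *Let $a\in(0,1)$ and $\eta=a/40$. Suppose that a random listed in-arborescence $T$ has marginals at most $2x^-$, and that some $\eta$-partition of the $+$ side satisfies*
$$\sum_J\mathbb E\,G(J,T)\ge a.$$
*Then the algorithm wins. The same holds with the sides exchanged.*

*Proof.* Apply Lemma 3. For each segment $J$, choose a path of $T$ attaining $G(J,T)$. For each node $S$ counted by $G(J,T)$, let $f_S$ be the first arc of this path that enters $S$. These arcs occur along the path in top-down order.

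If $S$ is in the band and $f_S$ is $x^-$-typical for some move, label $S$ with one such move. Let $\ell_m$ be the weight labelled $m$. By (2) and (5), for small $\tau$,
$$\sum_m\mathbb E\ell_m\ge a-2\eta-2(4\eta+12\tau)\ge a/2.$$
Typicality also gives
$$\Pr(S\text{ is labelled }m,\ f_S=e)\le4kP^S_{\sigma_m}(e). \tag{8}$$

**The plans.** Let $m$ be a move of the segment $J_m$, with source $\sigma$. Choose a uniform point $p\in J_m$, independently of $T$, and put $A=S_p$. If $A$ is not labelled $m$, there is no plan. Otherwise, generate the plan from the first node of $I_m$ down to $A$ according to $P_\sigma$ conditioned on $e_A=f_A$.

From $A$ downward, use natural level arborescences with the following substitutions. Fix a large constant $D>4k$. At the next node $S$ of $I_m$, call an arc $e$ *crowded* if
$$\Pr(\text{the plan exists and offers }e\text{ to }S\mid p)>(D-4k)P^S_\sigma(e).$$
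If $S$ is labelled $m$ and $f_S$ is not crowded, give $f_S$ to $S$. Otherwise $S$ takes its offer.

These plans are $D$-bounded, even conditionally on $p$. Down to $A$, this follows from (8). Natural transitions preserve the bound. Substitutions add at most $4kP^S_\sigma(e)$, and only on arcs that are not crowded.

The crowded arcs have $P^S_\sigma$-probability at most $1/(D-4k)$. By (8), crowding prevents a substitution at $S$ with probability at most $4k/(D-4k)$.

Let $\phi_m|J_m|$ be the weight of the nodes of $J_m$ to which the plan gives arcs of $T$. Without the losses from crowding, its expectation given $T$ is at least $\ell_m^2/(2|J_m|)$. Since $\sum_m|J_m|\le k$, Cauchy–Schwarz gives, for large $D$,
$$\sum_m|J_m|\,\mathbb E\phi_m\ge\frac{a^2}{8k}-\frac{4k^2}{D-4k}\ge\frac{a^2}{16k}.$$
Apply Lemma 5 with $\zeta=a^2/(32k^2)$ to the best of the at most $k$ families. We obtain a construction with
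$$\mathbb E\sum_Sy_S\,\mathbf 1(e_S\in T)\ge\gamma',$$
where $\gamma'>0$ depends only on $a$.

**Feasibility.** Let $H$ be the set of non-dummy entry arcs of the leaves. Consider reachability from $r$ in $H\cup T$, regarding the dummy tail as reachable. We show by induction on $|S|$ that all of $S$ is reachable whenever the entry arcs of $S$ and all its ancestors have reachable tails.

This is clear for leaves. Otherwise, take the children in an order that respects the level arborescence. Each offered arc has a reachable tail. A substituted arc also does, because $T$ leads to its tail from the tail of $f_A=e_A$, where $A$ is an ancestor. So the induction hypothesis applies to each child in turn.

Thus $r$ reaches every vertex. Since $T$ is an in-arborescence, $H\cup T$ is strongly connected.

**Cost.** An arc of $H\setminus T$ was chosen in a level arborescence and then passed down to its head. It is tight, and it is the entry arc of every node it enters. Hence
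$$c^+(H\setminus T)\le\sum_Sy_S\,\mathbf 1(e_S\notin T).$$
Since $c^-(T)=Y^-\le1$, we get $\mathbb E\,c(H\cup T)\le(2-\gamma')/(1-\tau)$. This is at most $2-\gamma'/2$ for small $\tau$. The algorithm finds a cheapest completion of every listed $T$, so it wins. ∎

## 5. Light triples

Write $u(A\to B)$ for the $u$-value of the arcs from $A$ to $B$. Let $R$ be a $-$ node avoiding $r$, and let $U$ be any vertex set with $R\not\subseteq U$. Then
$$x^-(R\to U\setminus R)\le x^-(R\setminus U\to U). \tag{9}$$
To see this, note that the $x^-$-value leaving $R\setminus U$ is at least 1, while that leaving $R$ is exactly 1. Thus $x^-(R\cap U\to V\setminus R)\le x^-(R\setminus U\to R\cap U)$. Adding $x^-(R\setminus U\to U\setminus R)$ to both sides proves (9).

For a triple with nodes $S=S_p$ and $R=R_q$, define
$$\mu^+=x^+(R\setminus S\to S),\qquad\mu^-=x^-(R\to S\setminus R).$$
In any decomposition of $x^+$ into members of $\mathcal F^+$, the arc entering $S$ has its tail in $R$ with probability $\mu^+$. Likewise, $\mu^-$ is the probability that the arc leaving $R$ has its head in $S$. By (9) and its reversal,
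$$\mu^-\le\mu^++d(S),\qquad \mu^+\le\mu^-+d(R).$$

Call the triple *$\rho$-light* if both $\mu^+$ and $\mu^-$ are at most $\rho$. Call it *$\rho$-heavy* if both are at least $\rho/2$. By (2), the triples that are neither have mass at most $24\tau/\rho$.

**Proposition 7.** *Let $a\in(0,1)$ and $\rho=a/100$. If the $\rho$-light triples have mass at least $a$, the algorithm wins.*

*Proof.* We use the following observation. Fix $q$ and a chain of $+$ nodes. The light triples with this $q$ and with $S_p$ in the chain have density at most $\rho$. Indeed, all their arcs leave $R_q$ and have heads in the largest of their nodes $S_p$.

Write $\Pi\ni p$ and $\Delta\ni q$ for the long paths of a triple. By symmetry, assume that light triples of mass at least $a/2$ satisfy $|\Delta|\le|\Pi|$. We discard three groups of them.

**(i) Ends of paths and large errors.** Discard triples with $z_p<\rho|\Pi|$, or $z_q>(1-\rho)|\Delta|$, or $d(S_p)>1$. Their mass is at most $2\rho+6\tau$.

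**(ii) A nearby leaf.** Let $q'$ be the point of $\Delta$ at distance $\rho|\Delta|$ above $q$. Discard the triple if the leaf of $\Pi$ lies in $R_{q'}$.

For fixed $\Pi$, these nodes $R_{q'}$ form a chain, and each has height at most $|\Pi|$. So the relevant points $q'$, and hence the relevant points $q$, have measure at most $|\Pi|$. By the observation, the discarded mass is at most $\rho\sum_\Pi|\Pi|\le\rho$.

**(iii) Very different scales.** Discard the triple if $z_p\ge|\Delta|/\rho$.

To bound this mass, fix a power of two $\theta$ and consider paths with $\theta\le|\Delta|<2\theta$. The nodes $S_p$ in question belong to the subtree $\mathcal T$ of $+$ nodes of height at least $\theta/\rho$. This subtree has $N_\theta$ leaves, where $N_\theta$ is the number of long paths of weight at least $\theta/\rho$.

Cut $\mathcal T$ just below its branching nodes. This gives at most $2N_\theta$ paths, called *stretches*. In each stretch $\Sigma$, let $B_\Sigma$ be the largest node that avoids $r$ and has $d\le1$, if one exists. The $x^-$-value entering $B_\Sigma$ is at most 2.

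Fix $q$ and any vertex $s\in R_q$. The triples with $s\in S_p$ have density at most $\rho$. So do those whose node $S_p$ lies in the same stretch as the lowest $\mathcal T$-node containing $s$. For every remaining triple, the whole stretch of $S_p$ avoids $s$.

Apply (9) with $U$ equal to the union of the nodes $B_\Sigma$ that avoid $s$. The remaining triples have density at most
$$\sum_\Sigma x^-(R_q\setminus B_\Sigma\to B_\Sigma).$$
At this scale, the points $q$ whose nodes contain a given vertex have measure at most $2\theta$. So the integral of this expression is at most $2\theta\cdot2\cdot2N_\theta$. Since $\sum_\theta\theta N_\theta\le2\rho$, group (iii) has mass at most $2\rho+16\rho$.

**The retained triples.** We have discarded mass at most $21\rho+6\tau$, so at least $a/4$ is retained for small $\tau$. Each retained triple satisfies $|\Delta|\ge\rho^2|\Pi|$. Also, $S(e)$ contains the leaf of $\Pi$, which lies outside $R_{q'}$. Thus
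$$g(e,\Delta)\ge\rho|\Delta|\ge\rho^3|\Pi|. \tag{10}$$

Apply Lemma 3 to the uncut $+$ long paths with $\eta=a/48$. Call a retained triple *usable* if $p$ is in a band and $e$ is $x^+$-typical at $S_p$ for some move. By (5), the usable triples have mass at least $a/4-6\eta=a/8$.

Choose the matching $M_i$ with probability $\pi_i$. For each matched edge, sample one of the triples it represents, in proportion to mass. If the triple is usable, give a plan to the first move $m$ of $\Pi$ for which $e$ is typical. Generate this plan from $P_{\sigma_m}$ conditioned on $e_{S_p}=e$, with no substitutions.

For this move, the pair $(e,p)$ has density at most $x_e^+/|\Pi|\le2kP_{\sigma_m}^{S_p}(e)/|\Pi|$. So the plans are $2k$-bounded. Usable triples have $\max(|\Pi|,|\Delta|)=|\Pi|$, and therefore
$$\sum_\Pi|\Pi|\Pr(\text{a move of }\Pi\text{ has a plan})\ge a/8 .$$

Apply Lemma 5 with $\zeta=a/(16k)$ to the best family. There are no substitutions, so it produces a random member of $\mathcal F^+$. This arborescence has marginals at most $2x^+$ and contains the matched arc of every executed plan. Its conditional means given $i$ are therefore feasible for the LP with objective (4). By (10), the optimum of that LP is at least some $a'>0$ depending only on $a$.

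Now choose $i$ with probability $\pi_i$, and draw a listed $T$ from the algorithm's decomposition of $u^i$. Its marginals are at most $2x^+$. Each $\Delta$ is matched at most once, so (3) gives $\sum_\Delta\mathbb E\,G(\Delta,T)\ge a'$. Proposition 6 completes the proof. ∎

## 6. Heavy triples and the proof of the theorem

By Proposition 7, for any fixed $a$ and small enough $\tau$, either the algorithm wins or
$$\text{the triples that are not }(a/100)\text{-heavy have mass at most }2a. \tag{11}$$
We will assume (11) for two values of $a$. Let $T^+$ and $T^-$ be random listed arborescences drawn from the decompositions of $x^+$ and $x^-$.

First take $a=1/20$, and put $\rho=1/2000$. For small $\tau$, the $\rho$-heavy triples have mass at least $0.8$. Set
$$\beta=1/40,\qquad a_1=\rho\beta/10,\qquad\eta=a_1/40.$$
On both sides, cut the long paths at all $\eta$-flexible links. For a triple, let $\Gamma\ni p$ and $J\ni q$ be its segments. By symmetry, assume that heavy triples of mass at least $0.4$ satisfy $|J|\le|\Gamma|$.

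Discard those for which $q$ is within $\beta|J|$ of the top of $J$. This loses mass at most $\beta$. For the others, let $q'$ be the point at distance $\beta|J|$ above $q$, and let $B$ be the bottom node of $\Gamma$. There are three types:

- *near*: $B\subseteq R_{q'}$ and $B\not\subseteq R_q$;
- *outside*: $B\not\subseteq R_{q'}$;
- *inside*: $B\subseteq R_q$.

**Near triples have mass at most $3\beta$.** For a near triple, let $N$ be the smallest node of $J$ containing $B$. The point $q$ lies within $\beta|J|$ below the interval of $N$. So it suffices to show that $\sum|J|\le3$, summed over the distinct pairs $(J,N)$ that arise.

Let $n^\pm(\theta)$ count the segments of weight at least $\theta$ on each side. For each $+$ segment counted, mark the smallest $-$ node containing its bottom node. If a pair $(J,N)$ arises with $|J|\ge\theta$, then $N$ is marked or has a mark in the subtree of a non-tall child. Unless $N$ is the lowest node arising for $J$, it also has a mark in the subtree of its tall child.

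At most $2n^+(\theta)$ nodes are marked or have marks in two child subtrees. So at most $n^-(\theta)+2n^+(\theta)$ pairs have $|J|\ge\theta$. Integrating over $\theta$ gives $\sum|J|\le Y^-+2Y^+\le3$.

Since $4\beta=0.1$, one of the following two cases holds.

**Case 1: outside triples have mass at least $0.2$.** The segments $J$ of these triples have total weight at least $0.2$. Fix one outside triple for each such $J$.

With probability at least $\rho/2$, the arc of $T^+$ entering $S_p$ has its tail in $R_q$. That tail reaches all of $S_p$, including a vertex of $B$ outside $R_{q'}$. In that event $G(J,T^+)\ge\beta|J|$. Hence
$$\sum_J\mathbb E\,G(J,T^+)\ge0.2\cdot\beta\rho/2=a_1,$$
and the algorithm wins by Proposition 6.

**Case 2: inside triples have mass at least $0.1$.** Their points $q$ have measure at least $0.1$. Fix one such triple and write $R=R_q$.

We have $B\subseteq R$, whereas $S_p\not\subseteq R$ because $S_p$ contains the head of $e$. So $\Gamma$ contains a node $S^*\not\subseteq R$ together with its tall child $w\subseteq R$. Their link was not cut. Thus, for every other child $u$ of $S^*$, the natural walk visits $w$ before $u$ with probability greater than $\eta$.

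Continue the walk after its first visit to $w$, and let $u$ be the next child it visits that is not contained in $R$. This child is independent of the walk before $w$. So with probability at least $\eta$, it was not visited before $w$. In that event its entry arc has its tail in $R$.

The head of this entry arc reaches all of $u$ within $u$. The natural arborescence therefore contains an arc $f$ leaving $R$ with $S(f)\subseteq u$. Since $u$ is not the tall child, every long path with a node entered by $f$ lies inside $u$. Moreover $R\not\subseteq u$, because $w\subseteq R$.

Call a triple *exposed* if $R_q$ is not contained in the top node of the long path $\Pi\ni p$. We have shown that, for each of these points $q$, there are arcs leaving $R_q$, of total $x^+$-value at least $\eta$, all of whose triples at $q$ are exposed. By (2), the exposed triples have mass at least
$$(1-\tau)(0.1\,\eta-6\tau)\ge\eta/20$$
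for small $\tau$.

Now use (11) with $a=\eta/100$, and put $\rho'=\eta/10^4$. The exposed $\rho'$-heavy triples have mass at least $\eta/40$. Discard those with $z_p>(1-\eta/80)|\Pi|$. The long paths $\Pi$ of the remaining triples have total weight at least $\eta/80$. Fix one remaining triple for each such $\Pi$.

With probability at least $\rho'/2$, the arc of $T^-$ leaving $R_q$ has its head in $S_p$. Every vertex of $R_q$ reaches this arc, including a vertex outside the top node of $\Pi$. Thus
$$\sum_\Pi\mathbb E\,G(\Pi,T^-)\ge\frac{\rho'}2\Big(\frac{\eta}{80}\Big)^2 .$$
The algorithm wins by Proposition 6, applied to the uncut long paths.

**Choosing $\tau$.** We have applied Propositions 6 and 7 finitely many times, with absolute constants that do not depend on $\tau$. Fix a rational $\tau>0$ small enough for all these applications and for the estimates above. Let $\gamma>0$ be the least of the resulting savings. Including the initial test in Section 3, the algorithm always returns a subgraph of cost at most $2-\min(\gamma,\tau^2)$. This proves the theorem. ∎
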